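\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\title[The multidimensional Tarry problem]{On the convergence exponent in the
multidimensional Tarry problem of Arkhipov, Chubarikov and Karatsuba}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\Der}{\operatorname{Der}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
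\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\begin{abstract}
We determine the convergence exponent of the singular integral in Tarry's problem for
polynomials of prescribed degree in each variable, in all dimensions and all degrees,
the multilinear and multiquadratic cases included. The same formula is proved for a
large class of other translation invariant monomial systems. It is deduced from an
exact computation of a log canonical threshold.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{section:intro}

Let $S\subset\Z_{\geq 0}^d$ be a \emph{lower set}, i.e., a nonempty finite set which
contains, together with any element, all elements of $\Z_{\geq 0}^d$ that are
coordinatewise smaller. Let $V_S(\R)$ be the real span of the monomials $x^\alpha$
$(\alpha\in S)$, and write $\ee(t):=\exp(2\pi\sqrt{-1}t)$. The \emph{singular integral}
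of Tarry's problem for $S$ is
\[
\Theta_S(p):=\int_{V_S(\R)/\R}|I(P)|^p\,dP,\qquad\text{where}\quad
I(P):=\int_{[0,1]^d}\ee(P(x))\,dx.
\]
For even $p$, it is the archimedean factor in the expected asymptotic formula for the
number of integral solutions of $\sum_{j=1}^p(-1)^j(x^{(j)})^\alpha=0$ $(\alpha\in S)$.
Hua \cite{Hua} asked for which $p$ it converges when $S=\{0,\dots,k\}$.
Arkhipov, Chubarikov and Karatsuba \cite{ACK79} showed that the answer is
$p>k(k+1)/2+1$ for $k\geq 2$. They then studied the boxes
\[
S=\{0,\dots,k_1\}\times\cdots\times\{0,\dots,k_d\}.
\]
For these they obtained convergence when $p>(|S|-1)\max_i k_i$, and the exact exponent
was left open (see \cite[Chapter 1]{ACK04}). Lower bounds and special cases are due to
Ikromov \cite{Ikr}.

For polynomials of bounded \emph{total} degree, the quadratic case was settled by
Mockenhaupt \cite{Moc}, and the case of two variables by Basu, Guo, Zhang and
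Zorin-Kranich \cite{BGZZ}. The latter paper bounds $|I(P)|$ by the volume of a sublevel
set of $P$. After this reduction, one has to measure the set of polynomials that have a
large sublevel set. The difficulty in higher dimensions is that the possible shapes of
sublevel sets cannot be listed. Moreover, for multilinear polynomials the reduction
itself loses almost a factor of two (see Example \ref{example:multilinear}).

In this article we replace shapes by divisorial valuations, and we do not classify them.
After some preparation in \S\ref{section:derivations}, we attach to a valuation a
lattice of polynomials in \S\ref{section:lattices}. Its index $W$ measures the set of
polynomials which are small on one given shape. In \S\ref{section:variation}, we
introduce a second number $\mu$, which measures how far the lattice moves with the
coefficients. The main point is that $\mu$ can exceed the contribution of translations
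only by as much as $W$ falls short of its maximum (Theorem \ref{theorem:key}). This
gives a log canonical threshold in \S\ref{section:lct}, and we return to oscillatory
integrals in \S\ref{section:analytic}.

Our main theorem answers the question for all boxes.

\begin{thm}\label{theorem:box}
Let $k_1,\dots,k_d\in\Z_{>0}$, and exclude the case $d=k_1=1$. Set
$S:=\prod_{i=1}^d\{0,\dots,k_i\}$. Then, for $p\in\R_{>0}$, we have
$\Theta_S(p)<\infty$ if and only if
\[
p>1+\frac{1}{2}\,\max_{1\leq i\leq d}k_i\cdot\prod_{i=1}^d(k_i+1).
\]
In particular, the exponent is $2^{d-1}+1$ for multilinear polynomials in $d\geq 2$
variables, and $3^d+1$ for multiquadratic polynomials.
\end{thm}

In the excluded case the exponent is $1$. Theorem \ref{theorem:box} is a special case
of the next result. For a lower set $S$, put
\begin{gather*}
Q_i(S):=\sum_{\alpha\in S}\alpha_i,\qquad Q(S):=\max_i Q_i(S),\\
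\ell_i(S):=1+\min\{\beta_i\mid\beta\text{ is a maximal element of }S\}.
\end{gather*}
Thus $\ell_i(S)\geq 2$ for all $i$ if and only if $S$ is a union of boxes with all
$k_i$ positive. Let $\Sigma_n:=\{0,e_1,\dots,e_n\}\subset\Z_{\geq 0}^n$ be the lower set
of affine functions in $n$ variables.

\begin{thm}\label{theorem:main}
Let $S\subset\Z_{\geq 0}^d$ $(d\geq 1)$ be a lower set with $\ell_i(S)\geq 2$ for all
$i$, and let $n\in\Z_{\geq 0}$. If $n=0$, assume that $\ell_i(S)\geq 3$ for some $i$.
Then the following are equivalent for $p\in\R_{>0}$:
\begin{enumerate}
\item $\Theta_{S\times\Sigma_n}(p)<\infty$.
\item $p>(n+1)Q(S)+1$.
\end{enumerate}
\end{thm}

The convergence in Theorem \ref{theorem:main} comes from a purely algebraic statement.

\begin{thm}\label{theorem:lct}
Let $S$ and $n$ be as in Theorem \ref{theorem:main}. Set $m:=n+1$ and $p:=mQ(S)+1$.
On the affine space $Z:=V_S(\C)^m\times(\C^d)^p$, consider the ideal
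\[
\fa:=\left(P_l(x^{(j)})\;\middle|\;1\leq l\leq m,\ 1\leq j\leq p\right).
\]
Then $\lct(Z;\fa)=m|S|$.
\end{thm}

Several ingredients of the proof are borrowed. The number $W$ is a relative version of
the vanishing order of basis type divisors in K-stability \cite{FO,BJ}.
Differentiating in the direction of parameters is an idea of Ein, K\"uchle and
Lazarsfeld \cite{EKL}, and we compute log discrepancies by logarithmic derivations, in
the spirit of \cite{Tem}. The analytic reduction rests on \cite{BGZZ}.

We do not treat all lower sets. Some assumption on $S$ is necessary for the formula in
Theorem \ref{theorem:main}; see \S\ref{section:appendix}.

Below, $A_Z(E)$ is the log discrepancy of a prime divisor $E$ over $Z$, so that
$\lct(Z;\fa)=\inf_E A_Z(E)/\ord_E(\fa)$. The letter $C$ stands for positive constants
which may change from line to line.

\section{Derivations of divisorial fields}\label{section:derivations}

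This section collects some standard facts, and one lemma of linear algebra.

\begin{definition}\label{definition:divisorial}
A \emph{divisorial field} is a finitely generated extension $L/\C$ together with a
surjective valuation $w\colon L^\times\to\Z$, trivial on $\C$, whose residue field
$\lambda$ has transcendence degree one less than that of $L$. We write $\sO_L$ for the
valuation ring and $\res\colon\sO_L\to\lambda$ for the residue map. For a subfield
$\C\subset K\subset L$, we set
\begin{align*}
D_L&:=\{\theta\in\Der_\C(L)\mid w(\theta f)\geq w(f)\text{ for all }f\in L\},\\
D_{L/K}&:=\{\theta\in D_L\mid\theta|_K=0\}.
\end{align*}
\end{definition}

\begin{lemma}\label{lemma:derivations}
Let $L$ be a divisorial field.
\begin{enumerate}
\item\label{derivations1}
Take $z_1\in L^\times$ with $w(z_1)\neq 0$, and units $z_2,\dots,z_r$ whose residues
form a transcendence basis of $\lambda$. Then the $z_i\partial/\partial z_i$ form an
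$\sO_L$-basis of $D_L$.
\item\label{derivations2}
Let $\C\subset K\subset L$ be a subfield on which $w$ is nontrivial. Then $K$ is
divisorial after rescaling $w|_K$, and the sequence
\[
0\to D_{L/K}\to D_L\to D_K\otimes_{\sO_K}\sO_L\to 0
\]
is exact. In particular, there is an $\sO_K$-linear map $D_K\to D_L$,
$\theta\mapsto\theta^+$, with $\theta^+|_K=\theta$. If $L/K$ is finite, then
$D_L=D_K\otimes\sO_L$.
\item\label{derivations3}
Let $L$ be the function field of an affine space $Z$ with coordinates
$y_1,\dots,y_r$, and let $w=\ord_E$ for a prime divisor $E$ over $Z$. Then the image of
$D_L\to\sO_L^r$, $\theta\mapsto(\theta y_i)_i$, has colength $A_Z(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Lemma 2.45]{KM}, $\sO_L$ is the local ring of a smooth variety at the generic
point of a prime divisor $E$. The module $D_L$ is dual to the stalk of
$\Omega^1(\log E)$. The fiber of this sheaf is an extension of $\lambda$ by
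$\Omega^1_{\lambda/\C}$ through the Poincar\'e residue. The form $dz_1/z_1$ has residue
$w(z_1)\neq 0$, and the other $dz_i/z_i$ give a basis of $\Omega^1_{\lambda/\C}$.
Nakayama's lemma gives \eqref{derivations1}. The colength in \eqref{derivations3} is the
order of $dy_1\wedge\cdots\wedge dy_r$ as a section of $\Omega^r(\log E)$, which is
$A_Z(E)$.

In \eqref{derivations2}, the field $K$ is divisorial by Abhyankar's inequality for
$K/\C$ and for $L/K$. Choose elements as in \eqref{derivations1} for $K$, and complete
them by units to such elements for $L$. The remaining assertions are then read off from
the two bases.
\end{proof}

\begin{lemma}\label{lemma:base-change}
In Lemma \ref{lemma:derivations} \eqref{derivations2}, assume that $L/K$ is purely
transcendental. Then there are a finite extension $K'/K$ and an extension of $w$ to
$L':=L\otimes_KK'$ such that $K'$ and $L'$ have a common uniformizer, and the residue
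field of $K'$ is algebraically closed in that of $L'$.
\end{lemma}

\begin{proof}
Write $\pi=u\varpi^e$, where $\pi$ and $\varpi$ are uniformizers of $K$ and $L$, and
$u$ is a unit. The extension $L(\pi^{1/e})=L(u^{1/e})$ is unramified over $L$. Hence,
after adjoining $\pi^{1/e}$, we have a common uniformizer.

Let $\kappa$ be the residue field of $K$. Its algebraic closure in $\lambda$ is a finite
extension $\kappa(\gamma)$. Lift the minimal polynomial of $\gamma$ to a monic
$f\in\sO_K[X]$, and put $K':=K[X]/(f)$. This is unramified over $K$ with residue field
$\kappa(\gamma)$. The ring $\sO_L[X]/(f)$ is \'etale over $\sO_L$. Its localization at
the maximal ideal given by $X\mapsto\gamma$ is the required valuation ring, since its
residue field is $\lambda$.
\end{proof}

\begin{lemma}\label{lemma:hopf}
Let $\kappa\subset\lambda$ be fields of characteristic zero, with $\kappa$ algebraically
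closed in $\lambda$.
\begin{enumerate}
\item\label{hopf1} \textup{(Hopf's lemma, cf.\ \cite{HLX})}
For nonzero finite dimensional $\kappa$-subspaces $A,B\subset\lambda$, the span $AB$ of
the products satisfies $\dim AB\geq\dim A+\dim B-1$.
\item\label{hopf2}
Let $U$ be an $r$-dimensional $\lambda$-vector space. Let $\Xi\subset U$, $H\subset U^*$
and $G\subset\lambda$ be $\kappa$-subspaces such that $H$ spans $U^*$ over $\lambda$ and
$h(\xi)\in G$ for all $h\in H$, $\xi\in\Xi$. If $\dim_\kappa H\leq\dim_\kappa G<\infty$,
then
\[
\dim_\kappa\Xi\leq r(\dim_\kappa G+1)-\dim_\kappa H.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{hopf1} Since $\lambda\otimes_\kappa\bar\kappa$ is a field, we may assume
$\kappa=\bar\kappa$. The projectivized kernel of $A\otimes B\to AB$ has codimension
$\dim AB$. It misses the Segre variety, whose dimension is $\dim A+\dim B-2$.

\eqref{hopf2} Choose a $\lambda$-basis $h_1,\dots,h_r$ of $U^*$ inside $H$. Let
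$H_j\subset\lambda$ be the set of coefficients of $h_j$ in the elements of
$H\cap\sum_{l\leq j}\lambda h_l$, and put
\[
\Xi_j:=\{h_j(\xi)\mid\xi\in\Xi,\ h_l(\xi)=0\text{ for }l<j\}.
\]
Then $1\in H_j$ and $\Xi_jH_j\subset G$. We get $\dim\Xi_j\leq\dim G+1-\dim H_j$, from
\eqref{hopf1} if $\Xi_j\neq 0$ and from $\dim H\leq\dim G$ otherwise. Now sum over $j$,
using $\sum_j\dim H_j=\dim H$ and $\sum_j\dim\Xi_j=\dim\Xi$.
\end{proof}

\section{Lattices of polynomials}\label{section:lattices}

In this section and the next, we fix divisorial fields $K\subset L$ with a common
uniformizer $\eps$, such that the residue field $\kappa$ of $K$ is algebraically closed
in the residue field $\lambda$ of $L$. We also fix $x_1,\dots,x_d\in\sO_L$ which are
algebraically independent over $K$. Thus $K[x]\subset L$ is a polynomial ring, with
partial derivatives $\partial_1,\dots,\partial_d$.

\begin{definition}\label{definition:lattice}
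For a lower set $S$, let $V_S\subset K[x]$ be the $K$-span of the $x^\alpha$
$(\alpha\in S)$. We set
\[
\Lambda_S:=V_S\cap\sO_L,\qquad
W(S):=\len\Big(\Lambda_S\Big/\bigoplus_{\alpha\in S}\sO_Kx^\alpha\Big).
\]
\end{definition}

The number $W(S)$ is finite. Indeed, $\partial_i$ extends to a derivation of $L$, and
$\eps^c\partial_i\in D_L$ for $c\gg 0$. So the valuations of all derivatives of elements
of $\Lambda_S$ are bounded below. By Taylor's formula, the same is true of their
coefficients.

For the rest of this section we fix an index $i$ and write $\partial:=\partial_i$. For
$j\in\Z_{\geq 0}$, the \emph{$j$-th slice} of $S$ is
$S(j):=\{\alpha\mid\alpha_i=0,\ \alpha+je_i\in S\}$. A \emph{string} is a nonempty
intersection of $S$ with a line parallel to $e_i$. If $\alpha$ is the top of a string
and $\beta\geq\alpha$ is maximal in $S$, then $\beta_i=\alpha_i$. Hence $\ell_i(S)$ is
the least cardinality of a string, and
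\begin{equation}\label{equation:Q-lower}
Q_i(S)\geq\tfrac12(\ell_i(S)-1)|S|.
\end{equation}

\begin{definition}\label{definition:chain}
Let $\sigma\in\Z_{\geq 0}$.
\begin{enumerate}
\item We set
$\Lambda_S^\sigma:=\{s\in V_S\mid\eps^{j\sigma}\partial^js\in\sO_L
\text{ for all }j\geq 0\}$.
\item We define $\rho\colon\Lambda_S^\sigma\to\lambda[y]$ by
\[
\rho(s):=\sum_{j\geq 0}\res\left(\eps^{j\sigma}\partial^js\right)\frac{y^j}{j!},
\]
and denote its image by $\bar V$. The kernel is $\eps\Lambda_S^\sigma$, so
$\dim_\kappa\bar V=|S|$.
\item For $j\geq 0$, we set
\begin{gather*}
n_j:=\dim_\kappa\left(\bar V\cap y^j\lambda[y]\right),\qquad g_j:=n_j-n_{j+1},\\
R_j:=|\{\alpha\in S\mid\alpha_i\geq j\}|,\qquad\delta_j:=R_j-n_j.
\end{gather*}
\end{enumerate}
\end{definition}

The lattices $\Lambda_S^\sigma$ increase with $\sigma$ and are equal to $\Lambda_S$ for
$\sigma\gg 0$. The operator $\eps^\sigma\partial$ preserves $\Lambda_S^\sigma$ and
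induces $d/dy$ on $\bar V$. Therefore $g_0\geq g_1\geq g_2\geq\cdots$. Since
$x_i\in\sO_L$, Taylor's formula gives
\begin{equation}\label{equation:zero}
\Lambda_S^0=\bigoplus_{j;\,S(j)\neq\emptyset}x_i^j\Lambda_{S(j)}.
\end{equation}

\begin{proposition}\label{proposition:index}
Set $\Delta W:=\len(\Lambda_S^{\sigma+1}/\Lambda_S^\sigma)$.
\begin{enumerate}
\item\label{index1} We have $\Delta W\leq Q_i(S)$. If $g_1=0$, then $\Delta W=0$.
\item\label{index2} If $\ell_i(S)\geq 2$, then $\Delta W\leq Q_i(S)-\frac12(g_0-g_1)$.
\item\label{index3} If $\ell_i(S)\geq 3$, then $\Delta W\leq Q_i(S)-(g_0-g_1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a basis $\{s_l\}$ of $\Lambda_S^\sigma$ and integers $c_l\geq 0$ such that
$\{\eps^{-c_l}s_l\}$ is a basis of $\Lambda_S^{\sigma+1}$. Then
$w(\eps^{j\sigma}\partial^js_l)\geq c_l-j$, so $y^{c_l}$ divides $\rho(s_l)$. Hence at
most $n_j$ of the $c_l$ are $\geq j$, and
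\begin{equation}\label{equation:index}
\Delta W=\sum_lc_l\leq\sum_{j\geq 1}n_j=Q_i(S)-\sum_{j\geq 1}\delta_j.
\end{equation}
The submodule $\Lambda_S^\sigma\cap\ker\partial^j$ is saturated of rank $|S|-R_j$. Its
image under $\rho$ consists of polynomials of degree $<j$, and so meets $y^j\lambda[y]$
trivially. Thus $\delta_j\geq 0$. If $g_1=0$, then $n_j=0$ for all $j\geq 1$. This
proves \eqref{index1}.

The number $R_{j-1}-2R_j+R_{j+1}$ counts the strings of cardinality $j$, and
$\delta_0=0$. If $\ell_i(S)\geq 2$, we obtain
\[
g_0-g_1=n_0-2n_1+n_2=2\delta_1-\delta_2\leq 2\delta_1.
\]
If $\ell_i(S)\geq 3$, we also obtain $0\leq g_1-g_2=-\delta_1+2\delta_2-\delta_3$.
Then $\delta_1\leq 2\delta_2$, which gives $g_0-g_1\leq\delta_1+\delta_2$. Now
\eqref{index2} and \eqref{index3} follow from \eqref{equation:index}.
\end{proof}

\section{The variation of lattices}\label{section:variation}

We keep the setting of \S\ref{section:lattices}. For $\theta\in D_K$ and $s\in K[x]$,
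let $\theta s\in K[x]$ be the result of applying $\theta$ to the coefficients of $s$.
For $\xi\in L^d$, write $\xi\cdot\nabla s:=\sum_i\xi_i\partial_is$.

\begin{definition}\label{definition:variation}
For a finitely generated $\sO_K$-module $\Gamma\subset K[x]\cap\sO_L$, we set
\begin{align*}
\sT(\Gamma)&:=\{\xi\in\sO_L^d\mid\xi\cdot\nabla s\in\sO_L\ \ (s\in\Gamma)\},&
a(\Gamma)&:=\len_{\sO_L}\left(\sO_L^d/\sT(\Gamma)\right),\\
D(\Gamma)&:=\{\theta\in D_K\mid\theta s\in\sO_L\ \ (s\in\Gamma)\},&
\mu(\Gamma)&:=\len_{\sO_K}\left(D_K/D(\Gamma)\right).
\end{align*}
Both conditions can be tested on generators of $\Gamma$, so both lengths are finite.
\end{definition}

Fix a map $\theta\mapsto\theta^+$ as in Lemma \ref{lemma:derivations}
\eqref{derivations2}, and put $\xi(\theta):=(\theta^+x_1,\dots,\theta^+x_d)\in\sO_L^d$.
The chain rule says that
\begin{equation}\label{equation:chain}
\theta^+(s)=\theta s+\xi(\theta)\cdot\nabla s\qquad(s\in K[x]).
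\end{equation}
Since $w(\theta^+(s))\geq w(s)$, it follows that
\begin{equation}\label{equation:D-T}
\theta\in D(\Gamma)\iff\xi(\theta)\in\sT(\Gamma).
\end{equation}

\begin{lemma}\label{lemma:step}
Take $s_1,\dots,s_h\in\Gamma\cap\eps\sO_L$, and set
$\Gamma':=\Gamma+\sum_l\sO_K\eps^{-1}s_l$. Let $H$ be the $\kappa$-span of the maps
\[
\sT(\Gamma)\to\lambda,\qquad\xi\mapsto\res(\xi\cdot\nabla s_l)\qquad(1\leq l\leq h).
\]
Let $G\subset\lambda$ be a $\kappa$-subspace with $h\leq\dim G<\infty$ which contains
$\res(\theta s_l)$ for all $l$ and all $\theta\in D(\Gamma)$. Then
\[
\mu(\Gamma')-\mu(\Gamma)\leq\left(a(\Gamma')-a(\Gamma)\right)(\dim G+1)-\dim H.
\]
\end{lemma}

\begin{proof}
The module $\sT(\Gamma')$ is the common kernel of the above maps. Hence
$U:=\sT(\Gamma)/\sT(\Gamma')$ is a $\lambda$-vector space of dimension
$a(\Gamma')-a(\Gamma)$, and $H$ spans $U^*$. By \eqref{equation:D-T}, the map
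$\theta\mapsto\xi(\theta)$ identifies $D(\Gamma)/D(\Gamma')$ with a $\kappa$-subspace
$\Xi\subset U$. Since $w(\theta^+(s_l))\geq 1$, equation \eqref{equation:chain} gives
\[
\res(\xi(\theta)\cdot\nabla s_l)=-\res(\theta s_l)\in G\qquad(\theta\in D(\Gamma)).
\]
We conclude by Lemma \ref{lemma:hopf} \eqref{hopf2}.
\end{proof}

\begin{corollary}\label{corollary:crude}
If $\Gamma\subset\Gamma'\subset\Lambda_S$ and $\Gamma'/\Gamma$ has finite length, then
\[
\mu(\Gamma')-\mu(\Gamma)\leq|S|\left(a(\Gamma')-a(\Gamma)\right).
\]
\end{corollary}

\begin{proof}
We may assume that the length is one. Apply Lemma \ref{lemma:step} with $h=1$ and
$G:=\res(\Lambda_S)$. Here $\dim G=|S|$ and $\dim H=a(\Gamma')-a(\Gamma)\in\{0,1\}$.
\end{proof}

For the chain in Definition \ref{definition:chain}, the first unit of $a$ costs less.

\begin{proposition}\label{proposition:variation}
Fix $S$, $i$ and $\sigma$, and assume that $g_1>0$. Then
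$r:=a(\Lambda_S^{\sigma+1})-a(\Lambda_S^\sigma)$ is positive, and
\[
\mu(\Lambda_S^{\sigma+1})-\mu(\Lambda_S^\sigma)\leq g_0-g_1+1+(r-1)|S|.
\]
\end{proposition}

\begin{proof}
Put $\Gamma:=\Lambda_S^\sigma$. We first check that every $\theta\in D(\Gamma)$
preserves $\Gamma$. If $s\in\Gamma$, then $\eps^{j\sigma}\partial^js\in\Gamma$ for all
$j$, and so
\[
\eps^{j\sigma}\partial^j(\theta s)=\theta\left(\eps^{j\sigma}\partial^js\right)
-j\sigma\,\frac{\theta\eps}{\eps}\,\eps^{j\sigma}\partial^js\in\sO_L.
\]

Choose $s_1,\dots,s_{g_1}\in\Gamma$ such that the $\rho(s_l)$ are divisible by $y$ and
their coefficients of $y$ are linearly independent over $\kappa$. Since $w(s_l)\geq 1$,
we have $\eps^{-1}s_l\in\Lambda_S^{\sigma+1}$. Let $\Gamma'$ and $H$ be as in Lemma
\ref{lemma:step}. The vector $\eps^\sigma e_i$ lies in $\sT(\Gamma)$, and
$\res(\eps^\sigma e_i\cdot\nabla s_l)$ is the coefficient of $y$ in $\rho(s_l)$.
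Therefore $\dim H=g_1$, and $r':=a(\Gamma')-a(\Gamma)$ is positive.

By the first paragraph we can take $G:=\res(\Gamma)$, whose dimension is $g_0\geq g_1$.
Since $g_0+1\leq g_0+g_1\leq|S|$, we get
\[
\mu(\Gamma')-\mu(\Gamma)\leq r'(g_0+1)-g_1\leq g_0-g_1+1+(r'-1)|S|.
\]
It remains to apply Corollary \ref{corollary:crude} to
$\Gamma'\subset\Lambda_S^{\sigma+1}$.
\end{proof}

The term $g_0-g_1$ occurs with opposite signs in Propositions \ref{proposition:index}
and \ref{proposition:variation}. To exploit this for one variable after another, we
allow several lower sets at once.

\begin{thm}\label{theorem:key}
Let $1\leq i\leq d+1$, and let $S_1,\dots,S_m$ be lower sets which involve only the
variables $x_i,\dots,x_d$ and are all contained in $S:=S_1$. Assume that
$\ell_j(S)\geq 2$ for $i\leq j\leq d$, and that one of the following holds:
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
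\item $m\geq 2$ and $S_2=S$.
\item $i\leq d$ and $\ell_i(S)\geq 3$.
\end{enumerate}
Then, for any $p\geq 1+\max_j\sum_{l=1}^mQ_j(S_l)$, we have
\[
\sum_{l=1}^mW(S_l)+\mu(\Lambda_S)\leq p\cdot a(\Lambda_S).
\]
\end{thm}

\begin{proof}
We use descending induction on $i$. If $i=d+1$, then $\Lambda_S=\sO_K$ and all terms
vanish. Let $i\leq d$, and form the slices and the lattices $\Lambda^\sigma_{S_l}$ with
respect to $x_i$. Set
\[
\Phi(\sigma):=\sum_{l=1}^m
\len\Big(\Lambda_{S_l}^\sigma\Big/\bigoplus_{\alpha\in S_l}\sO_Kx^\alpha\Big)
+\mu(\Lambda_S^\sigma)-p\cdot a(\Lambda_S^\sigma).
\]
We have to show that $\Phi(\sigma)\leq 0$ for $\sigma\gg 0$.

Consider the family of all nonempty slices $S_l(j)$, indexed by the pairs $(l,j)$. Its
members are contained in $S(0)$. We have $S(1)=S(0)$ because $\ell_i(S)\geq 2$. For any
direction $j'>i$, the strings of $S(0)$ are strings of $S$, and the sum of $Q_{j'}$ over
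the family equals $\sum_lQ_{j'}(S_l)$. So the family satisfies the assumptions for
$i+1$, in case (i). By \eqref{equation:zero} and the Leibniz rule, we have
$\sT(\Lambda_S^0)=\sT(\Lambda_{S(0)})$, and then $D(\Lambda_S^0)=D(\Lambda_{S(0)})$ by
\eqref{equation:D-T}. In view of \eqref{equation:zero}, the induction hypothesis says
exactly that $\Phi(0)\leq 0$. The following claim finishes the proof.

\begin{claim}\label{claim:monotone}
We have $\Phi(\sigma+1)\leq\Phi(\sigma)$ for all $\sigma\geq 0$.
\end{claim}

Let $g_0$ and $g_1$ be the numbers attached to $S$ and $\sigma$. If $g_1=0$, then
$\Lambda_S^{\sigma+1}=\Lambda_S^\sigma$. The same holds for every $S_l$, since
$\Lambda_{S_l}^\sigma=\Lambda_S^\sigma\cap V_{S_l}$. So $\Phi$ does not change.

Assume that $g_1>0$. Apply Proposition \ref{proposition:index} \eqref{index2} to $S_1$
and $S_2$ in case (i), or \eqref{index3} to $S_1$ in case (ii), and apply \eqref{index1}
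to the other $S_l$. In both cases,
\[
\sum_{l=1}^m\len\left(\Lambda_{S_l}^{\sigma+1}/\Lambda_{S_l}^\sigma\right)
\leq p-1-(g_0-g_1).
\]
Moreover $|S|\leq p$ by \eqref{equation:Q-lower}. With $r\geq 1$ as in Proposition
\ref{proposition:variation}, we obtain
\[
\Phi(\sigma+1)-\Phi(\sigma)\leq p+(r-1)|S|-pr\leq 0.\qedhere
\]
\end{proof}

\section{The log canonical threshold}\label{section:lct}

We now prove Theorem \ref{theorem:lct} and translate it into an estimate for sublevel
sets. After reordering the variables, we assume that $\ell_1(S)\geq 3$ if $m=1$.

\begin{proof}[Proof of Theorem \ref{theorem:lct}]
The ideal $\fa$ vanishes on the linear space $P_1=\cdots=P_m=0$, so
$\lct(Z;\fa)\leq m|S|$. Let $E$ be a prime divisor over $Z$ with $t:=\ord_E(\fa)>0$.
We must show that $A_Z(E)\geq m|S|t$. Put $L:=\C(Z)$, and let $K\subset L$ be the
subfield generated by the coefficients of $P_1,\dots,P_m$.

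Suppose that $\ord_E$ is trivial on $K$. Then the center of $E$ dominates $V_S(\C)^m$.
By generic smoothness, applied to the constant terms, a general $m$-tuple of polynomials
has Jacobian matrix of rank $m$ at each common zero. So $\fa$ defines a smooth
subvariety of codimension $mp$ near the generic point of the center. Hence
$A_Z(E)\geq mpt$, and $p\geq|S|$ by \eqref{equation:Q-lower}.

Suppose that $\ord_E$ is nontrivial on $K$. Replace $K\subset L$ by the fields in Lemma
\ref{lemma:base-change}, and let $t$ be the order of $\fa$ for the new normalized
valuation. Let $A$ be the colength of $D_L$ in $\sO_L^{m|S|+dp}$, with respect to the
coordinates of $Z$. By Lemma \ref{lemma:derivations}, we have
$A/t=A_Z(E)/\ord_E(\fa)$ and $A=A_0+A_1$, where $A_0$ and $A_1$ are the colengths of
the images of the injections
\begin{align*}
D_K&\to\Big(\bigoplus_{\alpha\in S}\sO_Kx^\alpha\Big)^m,&
\theta&\mapsto(\theta P_1,\dots,\theta P_m),\\
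D_{L/K}&\to(\sO_L^d)^p,&
\theta&\mapsto(\theta x^{(1)},\dots,\theta x^{(p)}).
\end{align*}

For each $j$, the point $x^{(j)}$ puts us in the setting of \S\ref{section:lattices}.
Let $\Lambda_j$ be the corresponding lattice $\Lambda_S$, with invariants $W_j$, $a_j$
and $\mu_j$. If $\theta\in D_{L/K}$ and $s\in\Lambda_j$, then
$\theta x^{(j)}\cdot\nabla s=\theta(s)\in\sO_L$. So the image of $D_{L/K}$ lies in
$\prod_j\sT(\Lambda_j)$, and
\begin{equation}\label{equation:A1}
A_1\geq\sum_{j=1}^pa_j.
\end{equation}

On the other hand, $P_l\in\eps^t\Lambda_j$ for all $l$. Any $\theta\in D(\Lambda_j)$
preserves $\Lambda_j$, hence also $\eps^t\Lambda_j$. So the image of $D(\Lambda_j)$,
whose colength is $A_0+\mu_j$, is contained in $(\eps^t\Lambda_j)^m$. Comparing
determinants gives $A_0+\mu_j\geq m(t|S|-W_j)$. By Theorem \ref{theorem:key} with $i=1$
and $S_1=\cdots=S_m=S$, we get
\[
A_0\geq m|S|t-(mW_j+\mu_j)\geq m|S|t-pa_j.
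\]
Averaging over $j$ and adding \eqref{equation:A1}, we obtain $A\geq m|S|t$.
\end{proof}

\begin{corollary}\label{corollary:sublevel}
For $P=(P_1,\dots,P_m)\in V_S(\R)^m$, set
\begin{align*}
F(P)&:=\vol\left\{x\in[0,1]^d\;\middle|\;|P_l(x)|\leq 1\text{ for all }l\right\},\\
F^*(P)&:=\sup_{u\in\R}F(P_1-u,P_2,\dots,P_m).
\end{align*}
Then, for any $q>mQ(S)+1$, the function $F$ lies in $L^q(V_S(\R)^m)$, and $F^*$ lies in
$L^q\left((V_S(\R)/\R)\times V_S(\R)^{m-1}\right)$.
\end{corollary}

\begin{proof}
Let $p:=mQ(S)+1$ and $|\fa|:=\max_{l,j}|P_l(x^{(j)})|$. Take a log resolution of $\fa$
over $\R$. Near each of its real points there are real coordinates $y_i$ in which
$|\fa|$ is comparable to $\prod|y_i|^{c_i}$ and the Jacobian is comparable to
$\prod|y_i|^{A_i-1}$. Theorem \ref{theorem:lct} gives $A_i\geq m|S|c_i$. Hence
$|\fa|^{-c}$ is locally integrable on $Z(\R)$ for all $c<m|S|$. By Fubini's theorem,
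scaling and Chebyshev's inequality, for any $\eta>0$ and $R\geq 1$ we have
\[
\int_{\|P\|\leq R}F(P)^p\,dP
=R^{m|S|}\vol\left\{\|P\|\leq 1,\ x^{(j)}\in[0,1]^d,\ |\fa|\leq R^{-1}\right\}
\leq C_\eta R^\eta.
\]
The standard sublevel set estimate \cite{CW} gives $F(P)\leq C(1+\|P\|)^{-c_0}$ for some
$c_0>0$. Take $\eta<c_0(q-p)$ and sum over dyadic shells. This shows that $F\in L^q$.

If $|u'-u|\leq 1$, then $F(P_1-u,P_2,\dots)\leq F((P_1-u')/2,P_2,\dots)$. Thus
\[
F^*(P)^q\leq\int_\R F\left((P_1-u')/2,P_2,\dots,P_m\right)^q\,du',
\]
and the second assertion follows from the first.
\end{proof}

\section{On the problem of Arkhipov, Chubarikov and Karatsuba}\label{section:analytic}

In this section, $S$ and $n$ are as in Theorem \ref{theorem:main}, and
$T:=S\times\Sigma_n$. We need the stationary set estimate on a varying domain. The
argument is that of \cite{BGZZ}, and we include it.

\begin{lemma}[{cf.\ \cite{BGZZ}}]\label{lemma:stationary}
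There is a constant $C$, depending only on $S$ and $n$, with the following property. For
$P_0,\dots,P_n\in V_S(\R)$ and intervals $J_1,\dots,J_n\subset\R$, the set
$X:=\{x\in[0,1]^d\mid P_l(x)\in J_l\ (1\leq l\leq n)\}$ satisfies
\[
\left|\int_X\ee(P_0(x))\,dx\right|\leq
C\sup_{u\in\R}\vol\{x\in X\mid|P_0(x)-u|\leq 1\}.
\]
\end{lemma}

\begin{proof}
Put $h(u):=\vol\{x\in X\mid u\leq P_0(x)\leq u+1/2\}$. By Fubini's theorem,
\[
\int_X\ee(P_0(x))\,dx=\pi\sqrt{-1}\int_\R h(u)\ee(u)\,du.
\]
By \cite{CLR}, the volume of the members of a semialgebraic family of subsets of
$[0,1]^d$ is a function of the parameters which is definable in the o-minimal structure
$\R_{\mathrm{an},\exp}$. By the uniform monotonicity theorem (see \cite{DM}), $\R$ is a
union of a bounded number of points and intervals on which $h$ is monotone. By the second
mean value theorem, each interval contributes at most $C\sup h$.
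\end{proof}

\begin{thm}\label{theorem:convergence}
If $p>(n+1)Q(S)+1$, then $\Theta_T(p)<\infty$.
\end{thm}

\begin{proof}
Write $P\in V_T(\R)$ as $P_0(x)+\sum_{l=1}^ny_lP_l(x)$ with $P_l\in V_S(\R)$. Then
\[
I(P)=\int_{[0,1]^d}\ee(P_0(x))\prod_{l=1}^n\psi(P_l(x))\,dx,\qquad
\psi(u):=\int_0^1\ee(yu)\,dy.
\]
Since $\psi(u)=(\ee(u)-1)/(2\pi\sqrt{-1}u)$ for $u\neq 0$, we have
\[
\psi(u)=\mathbf 1_{[-1,1]}(u)\int_0^1\ee(yu)\,dy
+\frac{\ee(u)-1}{2\pi\sqrt{-1}}\int_1^\infty
\left(\mathbf 1_{(1,R)}(u)-\mathbf 1_{(-R,-1)}(u)\right)\frac{dR}{R^2}.
\]
This has the form
$\psi(u)=\int_\Omega\mathbf 1_{J_\omega}(u)\ee(y_\omega u)\,d\nu(\omega)$. Here $\nu$ is
a complex measure, $J_\omega\subset[-R_\omega,R_\omega]$ is an interval,
$R_\omega\geq 1$, and $\int R_\omega^\gamma\,d|\nu|<\infty$ for all $\gamma<1$. By Lemma
\ref{lemma:stationary},
\[
|I(P)|\leq C\int_{\Omega^n}F^*\Big(P_0+\sum_{l=1}^ny_{\omega_l}P_l,\,
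\frac{P_1}{R_{\omega_1}},\dots,\frac{P_n}{R_{\omega_n}}\Big)\,d|\nu|^{\otimes n}.
\]
For $n=0$ this reads $|I(P)|\leq CF^*(P_0)$. By Minkowski's inequality and a linear
change of variables,
\[
\Theta_T(p)^{1/p}\leq C\,\|F^*\|_{L^p}
\left(\int_\Omega R_\omega^{|S|/p}\,d|\nu|\right)^n.
\]
The right hand side is finite by Corollary \ref{corollary:sublevel}, because $p>|S|$ by
\eqref{equation:Q-lower}.
\end{proof}

The converse is a covering argument, of the kind used in \cite{AN} and \cite{GIZZ}.

\begin{thm}\label{theorem:divergence}
If $p=(n+1)Q(S)+1$, then $\Theta_T(p)=\infty$.
\end{thm}

\begin{proof}
Reorder the variables so that $Q(S)=Q_1(S)$, and put $Q:=Q_1(T)=p-1$. Take a maximal
element $\beta$ of $T$. By our assumptions, $\beta_1\geq 1$ and $\beta\neq e_1$. In
particular $Q\geq 2$. Write the variables of $T$ as $(x_1,x')$, and put
$T^*:=T\setminus\{0\}$.

Let $\delta$ be the reciprocal of a positive integer. For $b\in\delta\Z\cap[0,1]$, set
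\[
\varphi_b(x):=\left(\left(\frac{x_1-b}{\delta}\right)^{\alpha_1}
(x')^{\alpha'}\right)_{\alpha\in T^*}\in\R^{T^*}.
\]
The linear map $\R^{T^*}\to V_T(\R)/\R$, $u\mapsto u\cdot\varphi_b$, is triangular with
determinant $\delta^{-Q}$. Let $B_b$ be the image of $[-1,1]^{T^*}$, and set
$M_\delta:=\sum_b\mathbf 1_{B_b}$.

Choose $\chi\geq 0$ on $\R^{T^*}$ such that $\chi\geq 1$ on $[-1,1]^{T^*}$ and
$\hat\chi$ is bounded and supported in $[-1,1]^{T^*}$. A rescaled product of Fej\'er
kernels will do. We have $\sum_b\chi(\varphi_b(x))\geq 1$ on the unit cube. Integrating
over the cube and using Fourier inversion, we get
\begin{equation}\label{equation:lower}
1\leq C\int_{V_T(\R)/\R}|I(P)|\,\delta^QM_\delta(P)\,dP.
\end{equation}

\begin{claim}\label{claim:overlap}
Set $p':=1+1/Q$, the exponent dual to $p$. The functions $\delta^QM_\delta$ are bounded
in $L^{p'}$, and tend to zero uniformly as $\delta\to 0$.
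\end{claim}

Suppose that $P\in B_b\cap B_{b'}$ has the coordinates $u$ and $u'$ with respect to $b$
and $b'$. Since $\beta+e_1\notin T$ and $\beta-e_1\in T^*$, we have
\[
u'_{\beta-e_1}=u_{\beta-e_1}+\beta_1u_\beta\cdot\frac{b'-b}{\delta}.
\]
Hence $|b'-b|/\delta\leq 2/|u_\beta|$, and so $M_\delta(P)\leq 5/|u_\beta|$. As
$Q\geq 2$, it follows that
\[
\int M_\delta^{p'}=\sum_b\int_{B_b}M_\delta^{1/Q}
\leq C\delta^{-1-Q}\int_{-1}^1|u_\beta|^{-1/Q}\,du_\beta\leq C\delta^{-Qp'}.
\]
Also $\delta^QM_\delta\leq 2\delta^{Q-1}$. This proves Claim \ref{claim:overlap}.

By the claim, $\delta^QM_\delta$ tends weakly to zero in $L^{p'}$. If $|I|$ were in
$L^p$, this would contradict \eqref{equation:lower}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{theorem:box} and \ref{theorem:main}]
Since $|I|\leq 1$, the function $\Theta_T(p)$ is nonincreasing in $p$. Theorem
\ref{theorem:main} therefore follows from Theorems \ref{theorem:convergence} and
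\ref{theorem:divergence}.

For a box $S$ we have $\ell_i(S)=k_i+1$ and $Q_i(S)=k_i|S|/2$. If some $k_i$ is at least
$2$, apply Theorem \ref{theorem:main} with $n=0$. Otherwise $d\geq 2$ and the box equals
$\{0,1\}^{d-1}\times\Sigma_1$. Theorem \ref{theorem:main} with $n=1$ then gives the
exponent $2\cdot 2^{d-2}+1$.
\end{proof}

\appendix

\section{On the assumptions}\label{section:appendix}

The following two examples explain the conditions imposed on $S$ and $n$.

\begin{example}\label{example:multilinear}
Let $S=\{0,1\}^d$ with $d\geq 2$, and let $m=1$. If $P$ lies in a narrow open cone around
$x_1-1/2$, then $P$ has a zero on every unit segment of the cube parallel to $e_1$. So
$F(P)\geq c/\|P\|$ for some $c>0$ when $\|P\|$ is large. Hence $F\notin L^q$ for
$q\leq 2^d$, although $Q(S)+1=2^{d-1}+1<2^d$. Thus Corollary \ref{corollary:sublevel}
fails here, and so does Theorem \ref{theorem:lct}. This is why multilinear polynomials
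are handled through pairs of polynomials in one variable fewer.
\end{example}

\begin{example}\label{example:simplex}
Let $S=\{\alpha\in\Z_{\geq 0}^2\mid\alpha_1+\alpha_2\leq k\}$ with $k\geq 2$. Then
$\ell_1(S)=\ell_2(S)=1$ and $Q(S)=k(k+1)(k+2)/6$. By \cite{BGZZ}, the convergence
exponent is $Q(S)+2$. So the formula $Q(S)+1$ does not extend to all lower sets.
\end{example}

\begin{thebibliography}{ACK04}

\bibitem[AN]{AN} M.~L.~Agranovsky and E.~K.~Narayanan,
\emph{$L^p$-integrability, supports of Fourier transforms and uniqueness for convolution
equations}, J. Fourier Anal. Appl. \textbf{10} (2004).

\bibitem[ACK79]{ACK79} G.~I.~Arkhipov, V.~N.~Chubarikov and A.~A.~Karatsuba,
\emph{Trigonometric integrals}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979).

\bibitem[ACK04]{ACK04} G.~I.~Arkhipov, V.~N.~Chubarikov and A.~A.~Karatsuba,
\emph{Trigonometric sums in number theory and analysis}, de Gruyter Exp. Math.
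\textbf{39}, 2004.

\bibitem[BGZZ]{BGZZ} S.~Basu, S.~Guo, R.~Zhang and P.~Zorin-Kranich,
\emph{A stationary set method for estimating oscillatory integrals}, arXiv:2103.08844.

\bibitem[BJ]{BJ} H.~Blum and M.~Jonsson,
\emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).

\bibitem[CW]{CW} A.~Carbery and J.~Wright,
\emph{Distributional and $L^q$ norm inequalities for polynomials over convex bodies in
$\R^n$}, Math. Res. Lett. \textbf{8} (2001).

\bibitem[CLR]{CLR} G.~Comte, J.-M.~Lion and J.-P.~Rolin,
\emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math.
\textbf{44} (2000).

\bibitem[DM]{DM} L.~van den Dries and C.~Miller,
\emph{Geometric categories and o-minimal structures}, Duke Math. J. \textbf{84} (1996).

\bibitem[EKL]{EKL} L.~Ein, O.~K\"uchle and R.~Lazarsfeld,
\emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).

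\bibitem[FO]{FO} K.~Fujita and Y.~Odaka,
\emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J.
\textbf{70} (2018).

\bibitem[GIZZ]{GIZZ} S.~Guo, A.~Iosevich, R.~Zhang and P.~Zorin-Kranich,
\emph{$L^p$ integrability of functions with Fourier support on a smooth space curve},
preprint, 2023.

\bibitem[HLX]{HLX} X.-D.~Hou, K.~H.~Leung and Q.~Xiang,
\emph{A generalization of an addition theorem of Kneser}, J. Number Theory \textbf{97}
(2002).

\bibitem[Hua]{Hua} L.-K.~Hua,
\emph{On the number of solutions of Tarry's problem}, Acta Sci. Sinica \textbf{1} (1952).

\bibitem[Ikr]{Ikr} I.~A.~Ikromov,
\emph{On the convergence exponent of trigonometric integrals}, Proc. Steklov Inst. Math.
\textbf{218} (1997).

\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori,
\emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math.
\textbf{134}, 1998.

\bibitem[Moc]{Moc} G.~Mockenhaupt,
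\emph{Bounds in Lebesgue spaces of oscillatory integral operators},
Habilitationsschrift, Siegen, 1996.

\bibitem[Tem]{Tem} M.~Temkin,
\emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in:
Nonarchimedean and tropical geometry, Simons Symposia, Springer, 2016.

\end{thebibliography}

\end{document}
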